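\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}

\title{On the quadratic Euler characteristic and \'etale cohomology}
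\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that over a field of characteristic different from $2$ which contains $\sqrt2$, the quadratic Euler characteristic of a smooth projective variety is given by an explicit formula in terms of the Galois action on its $\ell$-adic cohomology. Without $\sqrt2$, this action does not determine it in general. We deduce that over such fields the quadratic Euler characteristic only depends on numbers of points over finite fields, and that it is a birational invariant of Calabi-Yau varieties, in characteristic zero as well as in odd characteristic.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $k$ be a field of characteristic different from $2$. A smooth projective $k$-scheme $X$ defines a dualizable object of the stable motivic homotopy category. The trace of its identity is an element $\chi(X)$ of the Grothendieck-Witt ring $GW(k)$, called the \emph{quadratic Euler characteristic} (\cite{Hoy}, \cite{Lev}). Its rank is the usual Euler characteristic, so the new information lies in its class in the Witt ring $W(k)$. By a theorem of Levine and Raksit (\cite{LR}), this class is zero if $X$ has odd dimension, and is the class of the intersection form on $H^m(X,\Omega^m_X)$ if $X$ has dimension $2m$. For $m=0$ one finds the trace form of an \'etale algebra.

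\subsection{}
The first invariants of this form are known to be related to the Galois action on the \'etale cohomology of $X$. In dimension $0$, Serre (\cite{Ser}) computed the second Hasse-Witt class of a trace form from the permutation representation, Kahn (\cite{Kah}) treated the higher classes, and Perlis (\cite{Per}) showed that the zeta function of a number field determines its trace form. In higher dimension, T.~Saito identified the discriminant with the determinant of $\ell$-adic cohomology (\cite{Sai1}); he also conjectured a formula for the second Hasse-Witt class and proved it in several cases (\cite{Sai2}). Over a general field these classes are far from classifying quadratic forms: if $-1$ is a square, they all vanish on the cube of the fundamental ideal. This leaves open the problem of whether the Galois action determines $\chi(X)$ itself.

The same difficulty appears in birational geometry. Birational Calabi-Yau varieties have the same Betti numbers by a theorem of Batyrev (\cite{Bat}), and Pajwani and P\'al were led to the corresponding problem for $\chi$ in their work on the Yau-Zaslow formula (\cite{PP}). In characteristic $0$ they obtain the equality of the ranks, the signatures and the discriminants. One cannot simply apply $\chi$ to a motivic integral, since the class of the affine line is sent to $\qf{-1}$, whose powers do not tend to zero.

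\subsection{}
The goal of this paper is to solve the first problem and to apply the solution to the second. Assume that $2$ is a square in $k$, and fix a prime $\ell\equiv3\pmod 8$ invertible in $k$. In Section~\ref{sec:trace} we attach a class $\Phi(V)\in W(k)\otimes\Z_{(2)}$ to every orthogonal $\ell$-adic representation $V$ of the absolute Galois group of $k$. It has the following description. Over the fixed field $k'$ of a Sylow pro-$2$ subgroup, $V$ becomes a sum of representations $\Ind_{E_j/k'}\varepsilon_{a_j}$, where $\varepsilon_a$ is the character defined by $\sqrt a$. Then $\Phi(V)$ is the unique class whose extension to $k'$ is $\sum_j\Tr_{E_j/k'}\qf{a_j}$. Our main result, proved in Section~\ref{sec:comp}, is the following:

\begin{theorem}[See Theorem~\ref{th:main}]
Let $k$ be a field of characteristic different from $2$ containing $\sqrt2$, and let $\ell\equiv3\pmod8$ be a prime invertible in $k$. Then for every smooth projective $k$-scheme $X$ we have\footnote{The group $W(k)$ has no odd torsion, so nothing is lost by tensoring with $\Z_{(2)}$.}
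\begin{align}
\chi(X)=\sum_i(-1)^i\,\Phi\big(H^{2i}(\overline X,\Q_\ell(i))\big)\quad\text{in }W(k)\otimes\Z_{(2)}.
\end{align}
In particular, the Galois representations $H^j(\overline X,\Q_\ell)$ determine $\chi(X)\in GW(k)$.
\end{theorem}

The hypothesis on $\sqrt2$ cannot be dropped: if $2$ is not a square in a field $k_0$, the last assertion fails over $k_0(a,b)$ (Remark~\ref{rm:sharp}). The theorem also gives a formula of Serre-Kahn type for all the Hasse-Witt classes in every dimension (Corollary~\ref{cor:sw}).

The proof starts from a Lefschetz pencil $f$ on $X$ and applies $\Phi$ to the cohomology of the double cover $u^2=t-f$, which gives a Witt class over $k(t)$. Its residue at infinity is expressed by the cohomology of $X$. Its other residues are the Hessians of $f$, whose traces add up to the quadratic Euler characteristic by Levine's Riemann-Hurwitz formula. We conclude with the reciprocity law for $W(k(t))$. Lefschetz pencils are used for the discriminant in \cite{Sai1}, and the idea of comparing the local monodromies of an integral transform goes back to Laumon's proof of the product formula (\cite{Lau}). The transform used here is the convolution with a quadratic Kummer sheaf (see \cite{Kat}).

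\subsection{}
In Section~\ref{sec:bir} we deduce that $\chi$ is determined by counting points over finite fields (Corollary~\ref{cor:count}); in characteristic $0$ this applies to singular and non-proper varieties as well. Combined with Batyrev's method, this gives the following result, whose proof does not use resolution of singularities:

\begin{theorem}[See Theorem~\ref{th:CY}]
Let $k$ be a field of characteristic different from $2$, and let $X$ and $Y$ be smooth projective varieties over $k$ which are birational and have trivial canonical bundles, or more generally which are $K$-equivalent. If $k$ contains $\sqrt2$, then $\chi(X)=\chi(Y)$ in $GW(k)$. In general, $\chi(X)-\chi(Y)$ has rank $0$ and its Witt class is a multiple of $\qf{1,-2}$.
\end{theorem}

When $2$ is not a square in $k$ we do not prove that the difference vanishes, and we know of no example where it does not.

\subsection{Conventions and notations}
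All base fields have characteristic different from $2$. For a field $F$ with separable closure $F^s$, we write $G_F=\operatorname{Gal}(F^s/F)$, and $\overline X=X\otimes_FF^s$ for an $F$-scheme $X$. Representations and actions of profinite groups are continuous, and quadratic forms are non-degenerate. For an \'etale $F$-algebra $A$, the transfer defined by the trace is denoted by $\Tr_{A/F}:W(A)\to W(F)$. We put $W(F)_{(2)}=W(F)\otimes\Z_{(2)}$.

\subsection{}
\label{num:witt}
We use the following standard facts on Witt rings (\cite[Chapters VII--IX]{Lam}). The map $W(F)\to W(F)_{(2)}$ is injective, and forms of odd rank are invertible in $W(F)_{(2)}$. The map $W(F)\to W(F')$ is injective if $F'/F$ is purely transcendental or is a union of finite extensions of odd degree. For $F'=F(\sqrt a)$ its kernel is the ideal generated by $\qf{1,-a}$.

For a field $\kappa$ we have $W(\kappa((\tau)))=W(\kappa)\oplus\qf{\tau}W(\kappa)$, and the \textbf{residue} is the projection to the second copy of $W(\kappa)$. Let $k$ be perfect. If $x$ is a closed point of $\A^1_k=\Spec k[t]$ and $a\in k(x)$ is the class of $t$, the completion of $k(t)$ at $x$ is $k(x)((\tau))$ with $\tau=t-a$. At infinity we take $\tau=1/t$. This defines residues $\partial_x$ and $\partial_\infty$ on $W(k(t))$, and the reciprocity law (\cite{GHKS}, \cite[IX \S4]{Lam}) reads
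\begin{align}
\label{eq:rec}
\partial_\infty=\sum_{x\in\A^1_k}\Tr_{k(x)/k}\circ\,\partial_x .
\end{align}

\subsection{}
\label{num:chi}
The class $\chi(X)$ is compatible with field extensions and disjoint unions, and its rank is the $\ell$-adic Euler characteristic of $X$. We also need the following identities in $W(k)$, where $k$ is perfect and $X$ is smooth projective of pure dimension $n$.
\begin{enumerate}
\item\label{it:zero} If $X=\Spec A$ has dimension $0$, then $\chi(X)=\Tr_{A/k}\qf1$ (\cite{Hoy}). If $n$ is odd, then $\chi(X)=0$ (\cite{Lev}, \cite{LR}).
\item\label{it:blow} If $\widetilde X$ is the blow-up of $X$ along a smooth closed subscheme $B$ of pure codimension $2$, then $\chi(\widetilde X)=\chi(X)-\chi(B)$ (\cite{Lev}).
\item\label{it:RH} Assume that $n\geqslant2$ is even. Let $f:X\to\PP^1_k$ be a morphism with finitely many critical points, all non-degenerate and lying over $\A^1_k$. For a critical point $y$, let $H_y\in k(y)^\times/k(y)^{\times2}$ be the Hessian determinant of $f$ at $y$. Then $\chi(X)=\sum_y\Tr_{k(y)/k}\qf{H_y}$. This is the quadratic Riemann-Hurwitz formula of \cite{Lev}.
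\end{enumerate}

\section{Trace forms and Galois representations}
\label{sec:trace}
In this section we construct the class $\Phi(V)$ and prove a vanishing result for symplectic representations. Throughout the section, $F$ is a field containing $\sqrt2$.

\subsection{}
\label{num:twist}
For a finite $G_F$-set $S$, let $q(S)\in W(F)$ be the class of the trace form of the associated \'etale algebra. The map $q$ extends to a ring homomorphism on virtual $G_F$-sets. It takes restriction to extension of scalars and induction to transfer.

We compute $q$ by twisting, as in \cite{Ser} and \cite{Fro}. Let $\rho:G_F\to D$ be a homomorphism to a finite group which acts by isometries on a quadratic space $M$ over $F$. The \textbf{twist} of $M$ is the quadratic space $M^\rho=(M\otimes_FF^s)^{G_F}$, where $G_F$ acts diagonally. The same construction applies to quadratic and hermitian modules over an \'etale $F$-algebra, and it commutes with orthogonal sums, transfers and exterior powers. For a $D$-set $S$, the twist of the space $F[S]$ with orthonormal basis $S$ has class $q(S)$.

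Suppose that $M$ has an orthonormal basis $(e_i)$ such that the set $S=\{\pm e_i\}$ is stable under $D$. Then $F[S]$ is the orthogonal sum of $\qf2\otimes F[S/\pm]$ and $\qf2\otimes M$. Since $2$ is a square, we get
\begin{align}
\label{eq:signed}
[M^\rho]=q(S)-q(S/\pm).
\end{align}

\begin{lemma}
\label{lm:dihedral}
Let $N\geqslant4$ be a power of $2$, let $D=\langle r,s\mid r^N=s^2=(rs)^2=1\rangle$, and let $z=r^{N/2}$. For every homomorphism $\rho:G_F\to D$ we have
\begin{align}
\label{eq:dihedral}
q(D/\langle s\rangle)-q(D/\langle s,z\rangle)=q(D/\langle rs\rangle)-q(D/\langle rs,z\rangle).
\end{align}
\end{lemma}
\proof
Consider the \'etale algebra $C=F[x]/(x^{N/2}+1)$ with the involution $\bar x=x^{-1}$, and let $A$ be the fixed subalgebra. Then $C=A\oplus Ax^{N/4}$, and in this basis the $A$-valued form $\nu(c)=c\bar c$ is $\qf{1,1}$. Let $r$ act on $C$ by multiplication by $x$, and $s$ by the involution. This action is $A$-linear and preserves $\nu$. The element $1+x$ is a unit, and we put $\pi=\nu(1+x)\in A^\times$.

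The elements $x^j$ with $0\leqslant j<N/2$ form an orthonormal basis of $C$ for the form $\frac4N\Tr_{A/F}\circ\,\nu$, and the $D$-set $\{\pm x^j\}$ is $D/\langle s\rangle$. Likewise the elements $x^j(1+x)$ form an orthonormal basis for $\frac4N\Tr_{A/F}\circ\,\pi^{-1}\nu$, and the $D$-set $\{\pm x^j(1+x)\}$ is $D/\langle rs\rangle$. Let $b$ be the binary form over $A$ obtained by twisting $\nu$. Since $4/N$ is a square in $F$, it follows from~\eqref{eq:signed} that the difference of the two sides of~\eqref{eq:dihedral} is $\Tr_{A/F}(\beta)$, where
\begin{align}
\beta=\qf{1,-\pi}\,b\in W(A).
\end{align}
As $\pi$ is a sum of two squares in $A$, we have $2\beta=0$. If $N=4$, then $\pi=2$ and $\beta=0$.

Assume that $N\geqslant8$, and let $\sigma$ be the $F$-automorphism $x\mapsto x^3$ of $C$. It preserves $A$, and we claim that it fixes $\beta$. First, we have $\sigma(\pi)=\pi\,(x-1+x^{-1})^2$. Next, $\det_A\circ\rho$ takes values in $\{\pm1\}$, so the determinant of $b$ is the class of an element $d\in F^\times$. Hence $b\simeq\qf{\lambda}\qf{1,d}$ for every unit $\lambda\in A$ represented by $b$; fix such a unit. The polynomial map $\varphi(c)=\sigma^{-1}(c^3)$ on $C\otimes_FF^s$ commutes with $D$ and with the Galois action on $F^s$. It therefore preserves $C^\rho$, and it satisfies $\nu(\varphi(c))=\sigma^{-1}(\nu(c))^3$. Thus $b$ represents $\sigma^{-1}(\lambda)^3$, so that $\qf{\lambda}\qf{1,d}\simeq\qf{\sigma^{-1}(\lambda)}\qf{1,d}$. This proves the claim.

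The element $w=x^{N/8}+x^{-N/8}$ of $A$ satisfies $w^2=2$ and $\sigma(w)=-w$. The idempotents $\frac12(1\pm w/\sqrt2)$ give a decomposition $A=A_+\times A_-$ whose factors are exchanged by $\sigma$. Therefore $\Tr_{A/F}(\beta)=2\Tr_{A_+/F}(\beta_{|A_+})=0$.
\endproof

\subsection{}
An element of $G_F$ is a \textbf{$2$-element} if it lies in a pro-$2$ subgroup. The \textbf{$2$-character} $\theta_V$ of a representation $V$ in characteristic $0$ is the restriction of its character to the $2$-elements. For a virtual $G_F$-set $S$, we write $\theta_S$ for the $2$-character of the associated virtual permutation representation. If $P$ is a Sylow pro-$2$ subgroup of $G_F$, we denote its fixed field by $F_P$. By~\ref{num:witt}, the map $W(F)_{(2)}\to W(F_P)_{(2)}$ is injective.

\begin{proposition}
\label{prop:brauer}
Let $S$ be a virtual $G_F$-set. If $\theta_S=0$, then $q(S)=0$.
\end{proposition}
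\proof
We may replace $F$ by $F_P$, so that $G_F$ acts through a finite $2$-group. By a theorem of Tornehave and Bouc (\cite[Corollary 6.16]{Bou}, see also \cite[Theorem 5.3]{BD}), a virtual set with zero character under a finite $2$-group is a $\Z$-linear combination of virtual sets obtained by inflation and induction from the following ones on subquotients $D$:
\begin{enumerate}
\item $D=(\Z/2)^2$, with $[D]-\sum_{|H|=2}[D/H]+2[D/D]$;
\item $D$ dihedral of order at least $8$, with $[D/\langle s\rangle]-[D/\langle s,z\rangle]-[D/\langle rs\rangle]+[D/\langle rs,z\rangle]$.
\end{enumerate}
Since $q$ takes induction to transfer, it suffices to treat these two cases over finite extensions of $F$. In the first case the Galois extension is obtained by adjoining two square roots $\sqrt a$ and $\sqrt b$. As $2$ is a square, the value of $q$ is $\qf{1,a,b,ab}-\qf{1,a}-\qf{1,b}-\qf{1,ab}+2=0$. The second case is Lemma~\ref{lm:dihedral}.
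\endproof

\begin{definition}
We denote by $\cR(F)$ the ring of conjugation invariant functions on the set of $2$-elements of $G_F$ whose restriction to a Sylow pro-$2$ subgroup $P$ is the character of a virtual $P$-set.
\end{definition}

\begin{proposition}
\label{prop:Phi}
There is a unique family of ring homomorphisms $\Phi:\cR(F)\to W(F)_{(2)}$, indexed by the fields $F$ containing $\sqrt2$, which is compatible with field extensions and satisfies $\Phi(\theta_S)=q(S)$ for every virtual $G_F$-set $S$.
\end{proposition}
\proof
If $G_F$ is a pro-$2$ group, every element of $\cR(F)$ has the form $\theta_S$, and Proposition~\ref{prop:brauer} defines a ring homomorphism $\Phi$. It is compatible with extensions between such fields.

In general let $\theta\in\cR(F)$, and let $S$ be a virtual $P$-set with character $\theta_{|P}$. The action of $P$ on $S$ extends to an open subgroup $H$ containing $P$: take $H=PU$, where $U$ is an open normal subgroup of $G_F$ such that $U\cap P$ acts trivially. Every $2$-element of $H$ is conjugate in $H$ to an element of $P$, so $\theta_S$ and $\theta$ agree on the $2$-elements of $H$. The formula for an induced character now shows that $\Ind_H^{G_F}S$ has $2$-character $\theta\cdot\theta_{G_F/H}$. Since $G_F/H$ has odd cardinality, we can put
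\begin{align}
\Phi(\theta)=q(\Ind_H^{G_F}S)\cdot q(G_F/H)^{-1}\in W(F)_{(2)}.
\end{align}
For every Sylow pro-$2$ subgroup $Q$, the extension of this class to $F_Q$ is $\Phi(\theta_{|Q})$, and this property characterizes it. Hence $\Phi$ is well defined, is a ring homomorphism, and is unique. It is compatible with an extension $F'/F$ because a Sylow pro-$2$ subgroup of $G_{F'}$ maps into one of $G_F$.
\endproof

In particular, let $E/F$ be a finite separable extension and let $a\in E^\times$. Comparing the \'etale algebras $E[x]/(x^2-a)$ and $E$, we find
\begin{align}
\label{eq:monomial}
\Phi(\Ind_{E/F}\varepsilon_a)=\Tr_{E/F}\qf a.
\end{align}

\begin{lemma}
\label{lm:unram}
Let $\theta$ be a conjugation invariant function on the $2$-elements of $G_F$ whose pull-back $\theta'$ to $G_{F((\tau))}$ lies in $\cR(F((\tau)))$. Then $\Phi(\theta')$ has zero residue.
\end{lemma}
\proof
A Sylow pro-$2$ subgroup $P'$ of $G_{F((\tau))}$ maps onto a Sylow pro-$2$ subgroup $P$ of $G_F$; let $N$ be the kernel. If $\theta'_{|P'}$ is the character of a virtual $P'$-set $S$, then averaging over the cosets of $N$ shows that $\theta_{|P}$ is the character of $S/N$. Hence $\theta\in\cR(F)$, and $\Phi(\theta')$ is extended from $F$.
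\endproof

\subsection{}
\label{num:ell}
In the rest of this section, $\ell\equiv3\pmod8$ is a prime invertible in $F$. Let $\gamma$ be the $2$-character of $\Q_\ell(1)$. The $2$-elements of $\Z_\ell^\times$ are $\pm1$, and $-1$ is not a square modulo $\ell$, so $\gamma=\varepsilon_{-\ell}$ on $2$-elements. The prime $\ell$ has the form $a^2+2b^2$ with $a,b\in\Z$, hence is a sum of two squares in $F$. Therefore
\begin{align}
\label{eq:gamma}
\gamma^2=1,\qquad 2\qf{1,-\ell}=0,\qquad 2\Phi(\gamma)=-2.
\end{align}

A $\Q_\ell$-representation $V$ of $G_F$ is \textbf{orthogonal} if it admits an equivariant non-degenerate symmetric form with values in $\Q_\ell$. We call it \textbf{symplectic} if it admits an equivariant non-degenerate alternating form with values in $\Q_\ell(j)$ for some \emph{odd} $j$. In both cases $\theta_V$ is the Brauer character of an $\F_\ell$-representation with a non-degenerate form of the same type. Indeed, let $\Lambda$ be maximal among the stable lattices contained in their dual. Then $\ell\Lambda^\vee\subset\Lambda$, and the representation $\Lambda/\ell\Lambda^\vee\oplus\Lambda^\vee/\Lambda$ has the required properties.

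The next two lemmas rely on the shape of the Sylow $2$-subgroups of finite classical groups (\cite{CF}), which we recover by counting. Let $v$ be the $2$-adic valuation. We have $v((-\ell)^i-1)=2+v(i)$ for $i\geqslant1$, and consequently
\begin{align}
\label{eq:val}
v_j:=v\Big(\prod_{i=1}^j(\ell^{2i}-1)\Big)=3j+v(j!).
\end{align}

\begin{lemma}
\label{lm:orth}
Let $V$ be an orthogonal $\Q_\ell$-representation of $G_F$. Then its restriction to a Sylow pro-$2$ subgroup is a sum of representations induced from characters of order at most $2$. In particular $\theta_V\in\cR(F)$, and we can define $\Phi(V)=\Phi(\theta_V)$.
\end{lemma}
\proof
A pro-$2$ group acts on $V$ through a finite quotient, so the restriction is determined by its character. By~\ref{num:ell}, it suffices to show that every orthogonal group over $\F_\ell$ has a subgroup of odd index which consists of signed permutation matrices in some basis. Let $B_n$ be the group of all signed permutation matrices of size $n$. We have $v(|B_{2j}|)=v_j$ and $v(|B_{2j+1}|)=1+v_j$.

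A form of rank $2j+1$ is similar to $\qf{1,\dots,1}$. The order of its orthogonal group has valuation $1+v_j$, so $B_{2j+1}$ has odd index. For a form of rank $2j\geqslant2$ the valuation is $1+v_{j-1}+v(\ell^j-e)$, where $e=1$ if the form is hyperbolic and $e=-1$ otherwise. For $\qf{1,\dots,1}$ we have $e=(-1)^j$, the valuation is $v_j$, and $B_{2j}$ has odd index. For $\qf{1,\dots,1,-1}$ we have $e=-(-1)^j$, the valuation is $2+v_{j-1}$, and $B_{2j-1}\times\{\pm1\}$ has odd index.
\endproof

\begin{lemma}
\label{lm:symp}
Let $V$ be a symplectic $\Q_\ell$-representation of $G_F$. Then $(1+\gamma)\theta_V$ lies in $\cR(F)$, and $\Phi((1+\gamma)\theta_V)=0$.
\end{lemma}
\proof
The function $(1+\gamma)\theta_V$ is the $2$-character of the orthogonal representation $V\oplus V^\vee$, which gives the first assertion. For the second, we may assume that $G_F$ is a pro-$2$ group. By~\ref{num:ell}, $\theta_V$ is the Brauer character of a homomorphism $G_F\to GSp_{2g}(\F_\ell)$ with multiplier $\gamma$. The stabilizer of an unordered orthogonal decomposition of $\F_\ell^{2g}$ into planes has order $(\ell-1)\,|SL_2(\F_\ell)|^g\,g!$, so it has odd index by~\eqref{eq:val}. Our representation is therefore a sum of representations induced from $2$-dimensional ones with determinant $\gamma$. Since $q$ takes induction to transfer, we are reduced to the Brauer character $\theta$ of a homomorphism $\rho:G_F\to GL_2(\F_\ell)$ with determinant $\gamma$.

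Identify $\F_\ell^2$ with $\F_{\ell^2}$. A Sylow $2$-subgroup $D$ of $GL_2(\F_\ell)$ has order $16$, and is generated by the multiplication $r$ by a primitive $8$-th root of unity and by the Frobenius $s$. We have $srs=r^3$ and $\det r=\det s=-1$. We may assume that $\rho$ takes values in $D$. The kernel of $\det$ on $D$ is the quaternion group. Hence $(1+\gamma)\theta$ comes from the function on $D$ which equals $4$ at $1$, equals $-4$ at $r^4$, and vanishes elsewhere. This is the character of the signed permutation representation $\Z[x]/(x^4+1)$, on which $r$ acts by multiplication by $x$ and $s$ by the automorphism $x\mapsto x^3$. By~\eqref{eq:signed}, the class $\Phi((1+\gamma)\theta)$ is that of the twist of $C=F[x]/(x^4+1)$ with the form $\frac14\Tr_{C/F}(c\bar c)$, where $\bar x=x^{-1}$.

The subalgebra of $C$ fixed by $s$ is $K=F[\delta]$, where $\delta=x+x^3$ satisfies $\delta^2=-2$ and $\bar\delta=-\delta$. The formula $h(c,c')=\frac12(c\bar c'+s(c\bar c'))$ defines a $D$-invariant hermitian form on the $K$-module $C$. It has the orthonormal basis $(1,x^2)$, and $h(c,c)=\frac14\Tr_{C/F}(c\bar c)$. Since $\det_Kr=\det_Ks=-1$, we have $\det_K\circ\rho=\gamma=\varepsilon_{-\ell}$. The twist of $h$ thus has determinant $-\ell$, and is isometric to the hermitian form $\qf{\lambda,-\ell\lambda}$ for some $\lambda\in F^\times$. The associated quadratic form is $\qf\lambda\qf{1,2}\qf{1,-\ell}$, whose class vanishes by~\eqref{eq:gamma}.
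\endproof

\section{The comparison formula}
\label{sec:comp}
In this section we prove the main theorem. Throughout the section, $k$ is a field containing $\sqrt2$, and $\ell\equiv3\pmod8$ is a prime invertible in $k$.

\subsection{}
\label{num:theta}
For a proper scheme $X$ over an extension $F$ of $k$, let $c(X)$ be the $2$-character of the virtual representation $\sum_j(-1)^jH^j(\overline X,\Q_\ell)$. Suppose that $X$ is smooth of pure dimension $n$. By Poincar\'e duality, $H^n$ and the sums $H^j\oplus H^{2n-j}$ for $j<n$ carry non-degenerate $(-1)^n$-symmetric forms with values in $\Q_\ell(-n)$. If $n=2m$, Lemma~\ref{lm:orth} shows that
\begin{align}
\theta_X:=\gamma^mc(X)
\end{align}
lies in $\cR(F)$. If $n$ is odd, Lemma~\ref{lm:symp} shows that $(1+\gamma)c(X)$ lies in $\cR(F)$ and that
\begin{align}
\label{eq:odd}
\Phi((1+\gamma)c(X))=0.
\end{align}

\subsection{}
\label{num:pencil}
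We first study the following situation. The field $k$ is perfect, $X$ is smooth projective of pure dimension $2m\geqslant2$, and $f:X\to\PP^1_k$ is a morphism with finitely many critical points, all non-degenerate and lying over $\A^1_k$. The fiber $Z=f^{-1}(\infty)$ is then smooth of pure dimension $2m-1$.

Let $\mathcal Y$ be the fiber product of $f$ and the morphism $\PP^1\times\A^1\to\PP^1$, $(u,t)\mapsto t-u^2$, and consider the projective morphism $t:\mathcal Y\to\A^1$. It is smooth along $u=\infty$, because $f$ is smooth along $Z$. Over $u\neq\infty$ it is the function
\begin{align}
\label{eq:susp}
f+u^2:f^{-1}(\A^1)\times\A^1\to\A^1.
\end{align}
Its critical points are therefore the points $(y,0)$, where $y$ is a critical point of $f$. The generic fiber $Y$ is smooth projective of pure dimension $2m$ over $k(t)$, and we now compute the residues of $\Phi(\theta_Y)\in W(k(t))_{(2)}$.

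\begin{lemma}
\label{lm:finite}
For every closed point $x$ of $\A^1_k$ we have
\begin{align}
\partial_x\Phi(\theta_Y)=(-1)^m\sum_y\Tr_{k(y)/k(x)}\qf{H_y},
\end{align}
where $y$ runs over the critical points of $f$ above $x$.
\end{lemma}
\proof
Put $\kappa=k(x)$, and let $\kappa((\tau))$ be the completion as in~\ref{num:witt}. By the Morse lemma, the function~\eqref{eq:susp} is given in the henselization at $(y,0)$ by
\begin{align}
\label{eq:quadric}
\tau=a_1x_1^2+\dots+a_{2m}x_{2m}^2+u^2,
\end{align}
where the $a_i$ lie in $k(y)^\times$ and their product represents $H_y$. The vanishing cycles at this point are the reduced cohomology of the affine quadric~\eqref{eq:quadric} over $k(y)((\tau))$ (\cite[XV \S2]{SGA7}). They are concentrated in degree $2m$, where they agree with the primitive cohomology of the projective quadric defined by $\qf{a_1,\dots,a_{2m},1,-\tau}$. After a Tate twist by $m$, this is the line spanned by the difference of the two families of maximal linear subspaces (\cite[XII \S3]{SGA7}). The Galois group acts on it by the character of the signed discriminant, which is $(-1)^m\tau H_y$.

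The long exact sequence of vanishing cycles thus gives, on the $2$-elements of $G_{\kappa((\tau))}$,
\begin{align}
\theta_Y=\gamma^mc(\mathcal Y_x)+\sum_y\Ind_{k(y)((\tau))/\kappa((\tau))}\,\varepsilon_{(-1)^m\tau H_y}.
\end{align}
The left-hand side and the sum over $y$ lie in $\cR(\kappa((\tau)))$, and hence so does $\gamma^mc(\mathcal Y_x)$. This last function is pulled back from $G_\kappa$, so it does not contribute to the residue by Lemma~\ref{lm:unram}. By~\eqref{eq:monomial}, the image of the sum under $\Phi$ is $(-1)^m\qf\tau\sum_y\Tr_{k(y)/\kappa}\qf{H_y}$.
\endproof

\begin{lemma}
\label{lm:infty}
We have $\partial_\infty\Phi(\theta_Y)=\Phi(\theta_X)$.
\end{lemma}
\proof
We work over $k((\tau))$, where $\tau=1/t$. The quotient of $Y$ by the involution $u\mapsto-u$ is $X$. The quadratic twist $Y'$ of this double cover by $t$ is given by $u^2=1-\tau f$. Decomposing the cohomology under the involution, we get
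\begin{align}
\label{eq:quadtwist}
c(Y)-c(X)=\varepsilon_\tau\cdot(c(Y')-c(X)).
\end{align}

Let $s$ be the coordinate on the target of $f$, and let $\mathcal C\subset\PP^1_s\times\PP^1_u$ be the curve of bidegree $(1,2)$ over $k[[\tau]]$ with affine equation $\tau s=1-u^2$. Its special fiber is the union of the three lines $u=1$, $u=-1$ and $s=\infty$. It is smooth over $k[[\tau]]$ except at the two points $(\infty,\pm1)$, where its equation is $\tau=(1-u^2)\,s^{-1}$. At the points of the special fiber with $s\neq\infty$, the projection from $\mathcal C$ to $\PP^1_s$ over $k[[\tau]]$ is \'etale.

The scheme $\mathcal Y'=X\times_{\PP^1_s}\mathcal C$ is projective over $k[[\tau]]$, with generic fiber $Y'$. Along its special fiber, it is \'etale over $X_{k[[\tau]]}$ where $s\neq\infty$, and smooth over $\mathcal C$ where $s=\infty$. It is therefore strictly semistable, and its special fiber consists of two copies of $X$ attached to $Z\times\PP^1$ along two disjoint copies of $Z$. The only non-zero sheaves of nearby cycles are $R^0\Psi=\Q_\ell$ and $R^1\Psi$, which is $\Q_\ell(-1)$ on the two copies of $Z$ and zero elsewhere; inertia acts trivially on both (\cite[XV]{SGA7} and smooth base change). Hence
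\begin{align}
c(Y')=\big(2c(X)+(1+\gamma)c(Z)-2c(Z)\big)-2\gamma c(Z)=2c(X)-(1+\gamma)c(Z).
\end{align}
We substitute this in~\eqref{eq:quadtwist} and multiply by $\gamma^m$. As $\gamma(1+\gamma)=1+\gamma$, we obtain
\begin{align}
\theta_Y=\theta_X+\varepsilon_\tau\cdot\big(\theta_X-(1+\gamma)c(Z)\big).
\end{align}
By~\eqref{eq:odd} applied to $Z$, we have $\Phi(\theta_Y)=\Phi(\theta_X)+\qf\tau\Phi(\theta_X)$ over $k((\tau))$, and the result follows.
\endproof

\begin{proposition}
\label{prop:even}
For every smooth projective $k$-scheme $X$ of pure dimension $2m$, we have $\chi(X)=(-1)^m\Phi(\theta_X)$ in $W(k)_{(2)}$.
\end{proposition}
\proof
Both sides are compatible with field extensions. By~\ref{num:witt} we may replace $k$ by the perfect closure of a rational function field over $k$, and so assume that $k$ is perfect and infinite. We use induction on $m$. The case $m=0$ follows from~\ref{num:chi}\eqref{it:zero} and Proposition~\ref{prop:Phi}.

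Let $m\geqslant1$. After composing a projective embedding of $X$ with a Veronese embedding, a general pencil of hyperplanes is a Lefschetz pencil on every component of $\overline X$ (\cite[XVII 2.5]{SGA7}). Since $k$ is infinite, we can choose such a pencil over $k$, together with a coordinate on it for which the member at infinity is smooth. Its base locus $B$ is smooth of pure dimension $2m-2$, and the blow-up $\widetilde X$ of $X$ along $B$ has a morphism $f:\widetilde X\to\PP^1$ as in~\ref{num:pencil}. By Lemmas~\ref{lm:finite} and~\ref{lm:infty}, the reciprocity law~\eqref{eq:rec} and the Riemann-Hurwitz formula~\ref{num:chi}\eqref{it:RH}, we have
\begin{align}
\Phi(\theta_{\widetilde X})=(-1)^m\sum_y\Tr_{k(y)/k}\qf{H_y}=(-1)^m\chi(\widetilde X).
\end{align}
The blow-up formula $c(\widetilde X)=c(X)+\gamma c(B)$ gives $\theta_{\widetilde X}=\theta_X+\theta_B$. By the induction hypothesis and~\ref{num:chi}\eqref{it:blow}, we conclude that
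\begin{align}
(-1)^m\Phi(\theta_X)=\chi(\widetilde X)+(-1)^{m-1}\Phi(\theta_B)=\chi(\widetilde X)+\chi(B)=\chi(X).
\end{align}
\endproof

\begin{theorem}
\label{th:main}
Let $X$ be a smooth projective $k$-scheme. Then the representations $H^{2i}(\overline X,\Q_\ell(i))$ are orthogonal, and
\begin{align}
\label{eq:main}
\chi(X)=\sum_i(-1)^i\,\Phi\big(H^{2i}(\overline X,\Q_\ell(i))\big)\quad\text{in }W(k)_{(2)}.
\end{align}
In particular, the characters of the representations $H^j(\overline X,\Q_\ell)$ determine $\chi(X)\in GW(k)$.
\end{theorem}
\proof
We may assume that $X$ has pure dimension $n$. Write $H^j=H^j(\overline X,\Q_\ell)$. The hard Lefschetz theorem (\cite[4.1.1]{Del}) gives isomorphisms $H^j\simeq H^{2n-j}(n-j)$. By Poincar\'e duality, each $H^j$ therefore carries a non-degenerate $(-1)^j$-symmetric form with values in $\Q_\ell(-j)$. So $H^j$ is symplectic for $j$ odd, and $H^{2i}(i)$ is orthogonal. Let $h_i$ be the $2$-character of $H^{2i}(i)$; we have $h_i=h_{n-i}$.

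If $n$ is odd, the terms of index $i$ and $n-i$ in~\eqref{eq:main} cancel, and the left-hand side is zero by~\ref{num:chi}\eqref{it:zero}. If $n=2m$, grouping the degrees $j$ and $2n-j$ gives
\begin{align}
\theta_X=h_m+\sum_{i<m}2\gamma^{m-i}h_i-\sum_{j<n,\ j\text{ odd}}(1+\gamma)\theta_{H^j}.
\end{align}
By Lemma~\ref{lm:symp} and~\eqref{eq:gamma}, we get $(-1)^m\Phi(\theta_X)=(-1)^m\Phi(h_m)+2\sum_{i<m}(-1)^i\Phi(h_i)$. This is the right-hand side of~\eqref{eq:main}, so the formula follows from Proposition~\ref{prop:even}. The last assertion holds because an element of $GW(k)$ is determined by its rank and its Witt class.
\endproof

\subsection{}
Recall that the \textbf{total Hasse-Witt class} of a form $\qf{a_1,\dots,a_r}$ is $\prod_i(1+(a_i))\in H^*(k,\Z/2)$; the definition extends multiplicatively to $GW(k)$. Restriction to a Sylow pro-$2$ subgroup is injective on $H^*(k,\Z/2)$. The following statement therefore computes the Hasse-Witt classes of $\chi(X)$ in all degrees, and in degree $2$ it should be compared with the conjecture of \cite{Sai2}.

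\begin{corollary}
\label{cor:sw}
Let $X$ be a smooth projective $k$-scheme of pure dimension $2m$, and let $P$ be a Sylow pro-$2$ subgroup of $G_k$. Then the character of $P$ on $\sum_j(-1)^jH^j(\overline X,\Q_\ell(m))$ is that of a virtual real representation. Its total Stiefel-Whitney class is the restriction to $P$ of the total Hasse-Witt class of $\qf{(-1)^m}\chi(X)$.
\end{corollary}
\proof
By~\ref{num:theta}, this character is that of a virtual $P$-set $S$. By Proposition~\ref{prop:even}, the virtual trace form of $S$ and $\qf{(-1)^m}\chi(X)$ have the same Witt class over $k_P$. They also have the same rank, so they agree in $GW(k_P)$. Finally, over a field containing $\sqrt2$, the total Hasse-Witt class of a trace form is the total Stiefel-Whitney class of the permutation representation (\cite{Kah}).
\endproof

\begin{remark}
\label{rm:sharp}
Let $k_0$ be a field in which $2$ is not a square, and let $F=k_0(a,b)$ with $a,b$ indeterminates. The first relation in the proof of Proposition~\ref{prop:brauer} shows that the schemes
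\begin{align}
X=\Spec\big(F(\sqrt a,\sqrt b)\times F\times F\big),\qquad Y=\Spec\big(F(\sqrt a)\times F(\sqrt b)\times F(\sqrt{ab})\big)
\end{align}
have isomorphic Galois representations on $\ell$-adic cohomology for every $\ell$. Their trace forms are $\qf{1,a,b,ab,1,1}$ and its multiple by $\qf2$. As $\qf{2,2}\simeq\qf{1,1}$, we find that $\chi(X)-\chi(Y)=\qf{1,-2}\qf{1,a}\qf{1,b}$ in $W(F)$. The iterated residue of this class at $a=0$ and $b=0$ is $\qf{1,-2}\neq0$. Hence $\chi(X)\neq\chi(Y)$.
\end{remark}

\section{Birational invariance}
\label{sec:bir}
In this section we apply Theorem~\ref{th:main} to varieties with the same numbers of points. Here $k$ is any field of characteristic different from $2$. The use of point counts follows \cite{Bat}, and the passage to Galois representations follows \cite{Ito} and \cite{Wan}.

\subsection{}
We say that two separated $k$-schemes of finite type $X$ and $Y$ have the \textbf{same point counts} if they admit separated models of finite type $\mathcal X$ and $\mathcal Y$ over a finitely generated subring $R\subset k$ such that, for every homomorphism from $R$ to a finite field $\F$, the fibers $\mathcal X_\F$ and $\mathcal Y_\F$ have the same number of $\F$-points. This property is preserved when $R$ is enlarged. If $k$ has characteristic $0$, then $\chi$ extends to a homomorphism from the Grothendieck ring of $k$-varieties to $GW(k)$ (\cite{ABOWZ}). We still denote this compactly supported Euler characteristic by $\chi$.

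\begin{corollary}
\label{cor:count}
Let $X$ and $Y$ have the same point counts. If $k$ has positive characteristic, assume that they are smooth and projective. Then $\chi(X)=\chi(Y)$ in $GW(k(\sqrt2))$.
\end{corollary}
\proof
We may assume that $\sqrt2\in k$. In characteristic $0$, resolution of singularities gives an identity $[X]-[Y]=[X']-[Y']$ in the Grothendieck ring, with $X'$ and $Y'$ smooth projective. This identity involves finitely many decompositions, which spread out, so $X'$ and $Y'$ have the same point counts. We may thus assume in all cases that $X$ and $Y$ are smooth and projective.

Choose $\ell$ as in Section~\ref{sec:comp}. After enlarging $R$, we may assume that it is normal, that it contains $1/\ell$, and that $\mathcal X$ and $\mathcal Y$ are smooth and projective over $R$. The action of $G_k$ on $H^j(\overline X,\Q_\ell)$ and $H^j(\overline Y,\Q_\ell)$ then factors through $\pi_1(\Spec R)$. For every $R\to\F$, the two fibers have the same zeta function. By purity (\cite[3.3.9]{Del}), the corresponding Frobenius element has the same trace on these two representations, for each $j$. The conjugates of these Frobenius elements are dense by the Chebotarev theorem, so the characters agree. We conclude by Theorem~\ref{th:main}.
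\endproof

\subsection{}
\label{num:Keq}
Two integral smooth projective $k$-schemes $X$ and $Y$ of dimension $n$ are \textbf{$K$-equivalent} if there are an integral proper $k$-scheme $T$ and birational morphisms $p:T\to X$ and $p':T\to Y$ such that the identification of $p^*\Omega^n_X$ with $p'^*\Omega^n_Y$ at the generic point extends to an isomorphism on $T$. This is the case if $X$ and $Y$ are birational and have trivial canonical bundles. Indeed, regular $n$-forms are birational invariants, so a single rational $n$-form trivializes both bundles, and we can take for $T$ the closure of the graph.

\begin{theorem}
\label{th:CY}
Let $X$ and $Y$ be $K$-equivalent. If $k$ contains $\sqrt2$, then $\chi(X)=\chi(Y)$ in $GW(k)$. In general, $\chi(X)-\chi(Y)$ has rank $0$ and its Witt class lies in $\qf{1,-2}W(k)$.
\end{theorem}
\proof
By Corollary~\ref{cor:count} and~\ref{num:witt}, it suffices to show that $X$ and $Y$ have the same point counts. We recall Batyrev's argument, in a form which is valid in any characteristic. Let $U\subset T$ be a dense open subscheme on which $p$ and $p'$ are open immersions. Spread out all the data of~\ref{num:Keq} over a finitely generated subring $R\subset k$. We may assume that $\mathcal X$ and $\mathcal Y$ are smooth projective of relative dimension $n$, that $\mathcal T$ is proper, and that $\mathcal U$ is fiberwise dense in $\mathcal X$ and in $\mathcal Y$.

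Fix a homomorphism $R\to\F$, and put $O=\F[[z]]$ and $L=\F((z))$. Each point of $\mathcal X(L)=\mathcal X(O)$ defines an $O$-lattice in the fiber of $\Omega^n_{\mathcal X/R}$ at this point. These lattices define Weil's canonical measure on the $L$-analytic manifold $\mathcal X(L)$. Its total mass is $|\mathcal X(\F)|/|\F|^n$, and the complement of $\mathcal U(L)$ has measure zero (\cite[\S2.2]{Wei}). The same holds for $\mathcal Y$. Every point of $\mathcal U(L)$ extends to a point of $\mathcal T(O)$, so the isomorphism of the two canonical bundles on $\mathcal T$ shows that the lattices coming from $\mathcal X$ and from $\mathcal Y$ coincide. The two measures therefore agree on $\mathcal U(L)$, and $|\mathcal X(\F)|=|\mathcal Y(\F)|$.
\endproof

\end{document}
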